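\documentclass[12pt,a4paper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,tikz-cd}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{thmintro}{Theorem}
\theoremstyle{definition}
\newtheorem{dfn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{example}[equation]{Example}
\newtheorem{question}[equation]{Question}

\newcommand{\R}{\mathbf{R}}
\renewcommand{\S}{\mathbf{S}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\del}{\partial}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\pr}{pr}

\title{A topological classification of Legendrians\\ up to stabilization}
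\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A closed Legendrian $\Lambda$ in the standard contact $\R^{2n+1}$ determines (1) a stable regular homotopy class, (2) the category of sheaves of spectra microsupported on $\Lambda$, and (3) the microlocalization functor from this category to twisted local systems on $\Lambda$. We prove that these are a complete set of stable invariants: they agree for $\Lambda$ and $\Lambda'$ if and only if $\Lambda\times\R^k$ and $\Lambda'\times\R^k$ are ambient contact isotopic for some $k$. The proof uses generating functions with coefficients in a Legendrian.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Legendrian immersions are classified by homotopy theory, through the $h$-principle of Gromov and Lees \cite{EM}. Legendrian embeddings are not. They can be told apart by holomorphic discs \cite{Chekanov-dga}, by generating functions \cite{Traynor}, and by sheaves \cite{GKS,STZ}. These methods show that two Legendrians are different. One would like a converse: if the invariants agree, in what sense are the Legendrians the same? In high dimensions the main known answer is Murphy's classification of loose Legendrians \cite{Murphy}, for which all these invariants vanish.

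Courte and Shende \cite{CS} recently settled the corresponding question for the generating functions of a \emph{fixed} Legendrian. After stabilization, these are classified by formal data together with a sheaf, provided the sheaf takes values in spectra. Here we prove a statement of the same shape for the Legendrians themselves.

\vspace{2mm}

Fix $n\geq1$. We call two closed Legendrians $\Lambda,\Lambda'\subset J^1\R^n$ \emph{stably isotopic} if, for some $k$, a contact isotopy of $J^1\R^{n+k}$ carries $\Lambda\times\R^k$ onto $\Lambda'\times\R^k$. Here $\R^k\subset T^*\R^k$ is the zero section, and a contact isotopy is any smooth path of contactomorphisms starting at the identity. No condition is imposed at infinity.

As usual, we regard $J^1\R^n$ as an open subset of the cosphere bundle of $\R^n\times\R$. Let $\CC_\Lambda$ be the category of compactly supported sheaves of spectra on $\R^n\times\R$ with microsupport at infinity in $\Lambda$. We put no finiteness condition on the stalks. Microlocalization is a functor
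\[\mu:\CC_\Lambda\to\mu\Sh_\Lambda\]
to the category of microsheaves on $\Lambda$. Microsheaves are local systems twisted by the stable Gauss map \cite{NS,Jin}, and they make sense for immersions. A \emph{stable regular homotopy} from $\Lambda$ to $\Lambda'$ is a path of Legendrian immersions $\Lambda\times\R^k\to J^1\R^{n+k}$ from the inclusion to a diffeomorphism onto $\Lambda'\times\R^k$. It induces a \emph{transport} equivalence $\mu\Sh_{\Lambda'}\simeq\mu\Sh_\Lambda$.

\begin{thmintro}\label{thm:main}
Two closed Legendrians $\Lambda,\Lambda'\subset J^1\R^n$ are stably isotopic if and only if there are a stable regular homotopy from $\Lambda$ to $\Lambda'$ and an equivalence of categories $\Phi$ for which the following square commutes up to isomorphism:
\begin{equation}\label{eq:square}
\begin{tikzcd}[column sep=large]
\CC_{\Lambda'}\arrow[r,"\Phi"]\arrow[d,"\mu"']&\CC_\Lambda\arrow[d,"\mu"]\\
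\mu\Sh_{\Lambda'}\arrow[r,"\mathrm{transport}"]&\mu\Sh_\Lambda.
\end{tikzcd}
\end{equation}
\end{thmintro}

There is no hypothesis on the topology or the Maslov class, and the Legendrians need not admit generating functions or sheaves of finite rank.

For connected $\Lambda$, the functor $\mu$ is restriction of scalars along a map of ring spectra $R_\Lambda\to A_\Lambda$, where $R_\Lambda$ is a Thom spectrum over the based loop space of $\Lambda$. Over a field, the analogue of $A_\Lambda$ is the Chekanov--Eliashberg algebra with loop space coefficients \cite{GPS,EL,AE}. So Theorem~\ref{thm:main} can be read as a converse to Chekanov's invariance theorem: taken over the sphere spectrum, the algebra is a complete stable invariant. We will not use this comparison.

The statement is modeled on Mazur's theorem that tangentially homotopy equivalent closed manifolds become diffeomorphic after multiplication by $\R^k$ \cite{Mazur}. Mazur's argument was brought to Legendrians by Courte \cite{Courte}. Stabilization is known to identify some distinct Legendrian knots \cite{DG}, and it is central to the study of Liouville sectors in \cite{LST}. It cannot be dropped from Theorem~\ref{thm:main} (Example~\ref{ex:zigzag}). If one asks for control at infinity, we expect further invariants of torsion type, as in \cite{AGI}; we do not treat that problem.

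\vspace{2mm}

To prove the theorem we must turn a functor into a contactomorphism. The intermediate object is a \emph{generating function for $\Lambda$ with coefficients in $\Lambda'$}. Roughly, this is a family of ordinary generating functions, parametrized by the front space of $\Lambda$, whose Legendrians hit $\Lambda'$ exactly when the parameter lies on the front of $\Lambda$. Such an $f$ has a germ $\gamma$, which induces a functor $\kappa_\gamma:\mu\Sh_{\Lambda'}\to\mu\Sh_\Lambda$. It gives a functor $\Phi_f$ on sheaves and an isomorphism $\theta_f:\mu\Phi_f\simeq\kappa_\gamma\mu$. It also gives a system $e(f)$ of contact embeddings of large balls, under which $\Lambda'\times\R^k$ pulls back to $\Lambda\times\R^k$. The next result is an analogue with coefficients of the theorem of Courte and Shende. The terms are defined in Sections~\ref{sec:emb}--\ref{sec:Sh}.

\begin{thmintro}\label{thm:gf}
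Let $\gamma$ be a germ of generating function for $\Lambda$ with coefficients in $\Lambda'$.
\begin{enumerate}
\item For every functor $\Phi:\CC_{\Lambda'}\to\CC_\Lambda$ and isomorphism $\theta:\mu\Phi\simeq\kappa_\gamma\mu$, a stabilization of $\gamma$ extends to an admissible function $f$ with $(\Phi_f,\theta_f)\simeq(\Phi,\theta)$. The same holds for a path of germs.
\item If admissible functions $f_0,f_1$ have germ $\gamma$ and $(\Phi_{f_0},\theta_{f_0})\simeq(\Phi_{f_1},\theta_{f_1})$, then $e(f_0)\sim e(f_1)$.
\end{enumerate}
\end{thmintro}

Two ideas are borrowed from \cite{CS}: to start from a thin double, as Guillermou did for sheaves \cite{Guillermou}, and to realize stable maps after adding quadratic forms. We do not analyze Reeb chords, however. The main step (Section~\ref{sec:comparison}) realizes a natural transformation between the functors $\Phi_f$ by an \emph{inequality} between functions, using Kuo's description of microlocal cut-off by wrapping \cite{Kuo}. Inequalities allow us to form cones, which gives existence. They also leave $e(f)$ unchanged, which gives uniqueness. Section~\ref{sec:examples} contains applications.

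\section{Stable embeddings}\label{sec:emb}

We give $J^1\R^m$ the contact form $\alpha=dz-p\,dx$. All contact maps preserve the coorientation.

\subsection{The Mazur trick}

\begin{dfn}
Let $\Sigma,\Sigma'\subset J^1\R^m$ be properly embedded Legendrians. For a closed ball $B\subset J^1\R^m$, consider the contact embeddings $\varphi$ of a neighborhood of $B$ into $J^1\R^m$ such that $\varphi^{-1}(\Sigma')=\Sigma$ on this neighborhood. A \emph{morphism} $\Sigma\to\Sigma'$ is a choice, for every $B$, of an isotopy class of such embeddings, compatible with restriction.
\end{dfn}

Morphisms compose in the evident way.

\begin{prop}\label{prop:mazur}
If there is an invertible morphism $\Sigma\to\Sigma'$, then a contact isotopy of $J^1\R^m$ carries $\Sigma$ onto $\Sigma'$.
\end{prop}
\begin{proof}
Let $\varphi_1$ represent the morphism on a ball $B_1$, and let $\psi$ represent its inverse on a ball $B_1'\supset\varphi_1(B_1)$. Then $\psi\varphi_1$ is isotopic to the inclusion of $B_1$. The contact Hamiltonian of this isotopy vanishes on $\Sigma$ wherever it is defined, so cutting it off gives an ambient isotopy preserving $\Sigma$. Composing $\psi$ with it, we get a representative $\psi_1$ of the inverse with $\psi_1\varphi_1=\id$ on $B_1$.

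In the same way we find $\varphi_2$ on a ball $B_2\supset\psi_1(B_1')$ with $\varphi_2\psi_1=\id$ on $B'_1$, and so on. Each $\varphi_{i+1}$ extends $\varphi_i$. If the balls exhaust, the union is a contactomorphism $\varphi$ of $J^1\R^m$ with $\varphi(\Sigma)=\Sigma'$.

Finally, every contactomorphism is contact isotopic to the identity. After a Heisenberg translation it fixes the origin. Conjugation by $(x,p,z)\mapsto(tx,tp,t^2z)$ then deforms it, as $t\to0$, into the connected group $\R_{>0}\times\mathrm{Sp}(2m,\R)$.
\end{proof}

\subsection{Stabilization and degeneration}\label{sec:degen}

If $\varphi^*\alpha=\lambda\alpha$, its \emph{stabilization} is the contact embedding $(\varphi,v,\lambda\eta)$, where $(v,\eta)\in T^*\R$. It gives a morphism $\Sigma\times\ell\to\Sigma'\times\ell$ when $\ell$ is the zero section or the fiber $T_0^*\R$. The Legendre transform exchanges these two lines and identifies the two morphisms. Indeed, $(\varphi,\lambda^tv,\lambda^{1-t}\eta)$ is contact for $\alpha-\eta\,dv+t\,d(v\eta)$, and the substitution $z\mapsto z+tv\eta$ makes this form standard without moving $\Sigma\times\ell$ or $\Sigma'\times\ell$. We use the two kinds of stabilization interchangeably.

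We write $e\sim e'$ if two morphisms agree after stabilization and composition on both sides with isomorphisms.

Suppose $\varphi_\eps$, $\eps>0$, is a smooth family of contact embeddings of open sets which exhaust $J^1\R^m$ as $\eps\to0$. Suppose also that the Legendrians $\varphi_\eps^{-1}(\Sigma')$ extend to a smooth family at $\eps=0$, with limit $\Sigma$. Near a given ball, isotopy extension provides contact embeddings $\psi_\eps$ for small $\eps$, with $\psi_0=\id$, which pull $\varphi_\eps^{-1}(\Sigma')$ back to $\Sigma$. The maps $\varphi_\eps\psi_\eps$ define a morphism $\Sigma\to\Sigma'$. It does not depend on the choices, and it is constant in smooth families of such \emph{degenerations}.

\section{Generating functions}\label{sec:GF}

\subsection{Generating functions with coefficients}

Let $X=\R^n\times\R\ni(x,z)$ and $X'=\R^n\times\R\ni(y,z')$ be the front spaces of $\Lambda$ and $\Lambda'$. Consider a smooth function $f(x,z,y,v)$ on an open subset of $E=X\times\R^n\times\R^N$. A point is \emph{critical} if $\del_vf=0$. The \emph{incidence locus} is
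\[C_f=\{\del_vf=0,\ (y,\del_yf,f)\in\Lambda'\}.\]
We say that $f$ \emph{generates} $\Lambda$ if these conditions hold transversally, $\del_zf>0$ along $C_f$, and $(x,-\del_xf/\del_zf,z)$ is a diffeomorphism $C_f\to\Lambda$. (If $\Lambda'$ were the origin in $J^1(\mathrm{point})$ and $f=z-F(x,v)$, this would be the classical notion.)

\begin{dfn}
A \emph{generating function for $\Lambda$ with coefficients in $\Lambda'$} is a function $f:E\to\R$ which generates $\Lambda$ and is
\begin{itemize}
\item \emph{positive}: there is a vector field $V=\del_z+\xi$, with $\xi$ bounded and tangent to $\R^N$, such that $Vf$ is positive and bounded;
\item \emph{tame}: for some $c>0$, the set where $|\del_vf|\leq c$ and $\mathrm{dist}((y,\del_yf,f),\Lambda')\leq c$ is compact.
\end{itemize}
A homotopy is a smooth family in which these conditions hold uniformly.
\end{dfn}

The \emph{diagonal} $\delta=z+\zeta\cdot(y-x)$, with fiber variable $\zeta\in\R^n$, is a generating function for $\Lambda$ with coefficients in $\Lambda$. If $f'$ is one for $\Lambda'$ with coefficients in $\Lambda''$, we define the \emph{composite}
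\[(f'*f)(x,z,u;y,v,v')=f'\big(y,f(x,z,y,v),u,v'\big),\]
with fiber variables $(y,v,v')$. Its incidence equations say that $(y,f,u,v')\in C_{f'}$, that $\del_vf=0$, and that $\del_yf=-\del_yf'/\del_{z'}f'$. So it generates $\Lambda$. The same equations, read approximately, show that it is tame. It is positive for $\del_z+\xi+(Vf)\xi'$.

\subsection{Germs}

A \emph{germ} is a function which generates $\Lambda$, considered only near its incidence locus. Two germs are \emph{stably homotopic} if they are joined by a path of germs after adding nondegenerate quadratic forms in new variables and changing the fiber variables linearly.

It is convenient to allow $\Lambda$ and $\Lambda'$ to be immersed, noncompact, or of different dimensions. A germ then lives on a manifold mapping to $E$ by a local diffeomorphism, and it includes the induced map $h:\Lambda\to\Lambda'$. For closed embedded Legendrians this gives nothing new up to stable homotopy. Indeed, choose an embedding $j:\Lambda\to\R^r$ and extend it to the domain of $f$. Then the incidence locus of $f-|w-j|^2$ embeds in $E\times\R^r$.

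Composition respects stable homotopy, since $f'(y,f+Q)=f'(y,f)+\lambda Q$ for a positive function $\lambda$, which can be deformed to $1$. The diagonal is a unit. For example $\delta*f=f(x,z,y-a,v)+\zeta\cdot a$, and we may replace $y-a$ by $y-ta$. The other side is similar.

\begin{lem}\label{lem:germs}
A stable regular homotopy from $\Lambda$ to $\Lambda'$ determines germs $\gamma$ and $\gamma'$, in opposite directions, such that $\gamma'*\gamma$ and $\gamma*\gamma'$ are stably homotopic to diagonals.
\end{lem}
\begin{proof}
Extend the immersions $\iota_t$ to contact immersions of a neighborhood of the zero section in $J^1(\Lambda\times\R^k)$. Over a relatively compact open set $O\subset\Lambda\times\R^k$, and for $t'$ close to $t$, the resulting correspondence has a generating function
\begin{equation}\label{eq:small}
z+\zeta\cdot(y-x)+H(x,\zeta,z),
\end{equation}
with $H=0$ for $t'=t$. This is a germ for $\iota_t|_O$ with coefficients in $\iota_{t'}|_O$. Letting $t'$ tend to $t$ shows that it is inverse to the germ with $t,t'$ exchanged. Composing along a subdivision, we get inverse germs between $\iota_0|_O$ and $\iota_1|_O$.

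For a linear map $A$ between bases, the germ $z+\zeta\cdot(y-Ax)$ pulls back Legendrians by $A$. The inclusion and the projection between $\R^n$ and $\R^{n+k}$ thus give germs between $\Lambda$ and $\Lambda\times\R^k$. They are inverse to each other, by the homotopy $(x,u)\mapsto(x,tu)$. The same holds for $\Lambda'$. Let $\gamma$ and $\gamma'$ be the threefold composites. The required homotopies involve only a compact part of $\Lambda\times\R^k$, and we take $O$ to contain it.
\end{proof}

\subsection{The embedding defined by a generating function}

Let $f$ be a generating function. Label each flow line of $V$ by the point $(x,y,\bar v)$ where it meets $\{z=0\}$. Then
\[\Theta_f=(y,x,\bar v;f):E\to\R^{2n+N}\times\R\]
is an open embedding. Write the points of $J^1\R^{2n+N}\subset S^*E$ as $dz-p\,dx-\eta\,db$, where $b=(y,v)$. For small $|\eta|$ these covectors are positive on $V$. So $\Theta_f$ induces a contact embedding of $\{|\eta|<c\}$ in $J^1\R^{2n+N}$. The preimage $\Sigma_f$ of $\Lambda'\times\R^{n+N}$ consists of the positive multiples of $df-p'dy$ with $(y,p',f)\in\Lambda'$.

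By definition $\Sigma_f$ meets $\{\eta=0\}$ transversally along $C_f$. By tameness, the part of $\Sigma_f$ where $|\eta|$ is small is therefore parametrized by $C_f$ and $\eta$. Under the dilations $(b,\eta)\mapsto(\eps b,\eta/\eps)$ it converges smoothly to $\Lambda\times T^*_0\R^{n+N}$. By Section~\ref{sec:degen} we obtain a morphism
\[e(f):\Lambda\times\R^{n+N}\to\Lambda'\times\R^{n+N}.\]
The possible $V$ form a convex set, so $e(f)$ depends only on the homotopy class of $f$.

\begin{prop}\label{prop:e}
\begin{enumerate}
\item Up to inserting isomorphisms, $e(f'*f)$ is a stabilization of $e(f)$ followed by a stabilization of $e(f')$.
\item If $Q$ is a nondegenerate quadratic form in new variables, then $e(f+Q)\sim e(f)$.
\item $e(\delta)$ is an isomorphism.
\end{enumerate}
\end{prop}
\begin{proof}
(1) Up to relabeling the flow lines, $\Theta_{f'*f}=(\Theta_{f'}\times\id)(\Theta_f\times\id)$. Dilate $(y,v)$ by $\eps$ and $(u,v')$ by $\eps'$. The parametrization above shows that, on any ball, the dilated Legendrians form a smooth family over a square $[0,\eps_0]^2$. Along $\eps'=\eps$ we get $e(f'*f)$. The second dilation commutes with $\Theta_f\times\id$, so for $\eps'\ll\eps$ we get the composite.

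(2) The map $\Theta_{f+Q}$ is $\Theta_f\times\id$ followed by the shear by $Q$, which pulls the new zero section back to the graph of $-dQ$. Dilating the new variables moves this graph to the fiber through linear Lagrangians, hence by a global isotopy. Now argue as in (1).

(3) The map $\Theta_\delta$ is a diffeomorphism and $V=\del_z$. The Legendrian $\Sigma_\delta$ is parametrized by $(x_0,p_0,z_0)\in\Lambda$ and $\eta=(\eta_y,\eta_\zeta)$ through
\[y=x_0,\qquad p=\zeta=p_0-\eta_y,\qquad x=x_0+\eta_\zeta,\qquad z=z_0+\zeta\cdot\eta_\zeta.\]
So its dilates are the images of $\Lambda\times T_0^*\R^{2n}$ under the lifts of a family of linear symplectic maps, smooth up to $\eps=0$. We can take these global contactomorphisms as the $\psi_\eps$.
\end{proof}

\subsection{Admissible functions}

For constructions we use a more flexible class. We may assume that the fronts of $\Lambda$ and $\Lambda'$ lie in the interior of $P'=[-1,1]^{n+1}$. We call $[-1,1]\subset\R_{z'}$ the \emph{window}. Let $P\subset X$ be a closed box.

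\begin{dfn}
A function $f$ defined near $P\times[-1,1]^n\times\R^N$ is \emph{confined} if $\{f\geq-c\}$ is compact for some $c>1$. It is \emph{admissible} if moreover $\del_zf>0$ at the critical points with value in the window, and $f$ generates a closed Legendrian whose front is interior to $P$.
\end{dfn}

These conditions persist for slightly larger open boxes $P_+\supset P$ and $P'_+\supset P'$. We work over such boxes and shrink them when needed. Changing $f$ only where its values lie outside the window is a homotopy of admissible functions.

\begin{lem}\label{lem:normalize}
An admissible function determines a generating function with the same germ and with bounded derivatives, uniquely up to homotopy. The construction works in families, and preserves the homotopy class of a function which is already a generating function.
\end{lem}
\begin{proof}
By a partition of unity there is $V=\del_z+\xi$, with $\xi$ compactly supported, such that $Vf>0$ where $|f|\leq1+2\sigma$, for some $\sigma>0$. Let $\varpi$ be nondecreasing, the identity on $[-1-\sigma,1+\sigma]$, and locally constant outside $[-1-2\sigma,1+2\sigma]$. Let $\beta\geq0$ vanish on the window and equal $1$ outside $[-1-\sigma,1+\sigma]$. For small $\eps>0$, the function $\varpi(f)+\eps\beta(f)z$ has positive derivative along $V$ everywhere. Precompose it, in each of the coordinates $x_i,z,y_i$, with an increasing embedding of $\R$ in the corresponding interval which is the identity except near the ends. All choices are joined by linear interpolation.
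\end{proof}

Thus $e(f)$ is defined for admissible $f$.

To stabilize, we first arrange that $f=-|v|^2$ outside a compact set. Then we add a \emph{bent form} $q(w)=\beta(|w_+|)-|w_-|^2$. Here $\beta(r)=r^2$ on a long interval, after which $\beta$ rises to a single large maximum and decreases to $-\infty$. The critical points with $w\neq0$ have values far above the window, so $f+q$ is admissible. The functions $\lambda^2q(w/\lambda)$, $1\leq\lambda\leq\infty$, join $q$ to a quadratic form, so $e(f+q)\sim e(f)$.

\begin{dfn}
Admissible functions are \emph{equivalent} if they are related by stabilizations, fiberwise diffeomorphisms, and homotopies which are constant near the incidence locus.
\end{dfn}

A fiberwise diffeomorphism is isotopic to a constant linear one. So equivalent functions have $e(f)\sim e(f')$. The next proposition is where we profit from having no condition at infinity.

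\begin{prop}\label{prop:inequality}
Let $f_0\geq f_1$ be admissible functions which have the same incidence locus $C$ and agree near it. Then $e(f_0)\sim e(f_1)$.
\end{prop}
\begin{proof}
Let $\rho(s)$ be $0$ for $s\leq0$ and $1$ for $s\geq1$, with $\rho'>0$ in between. Put $F=f_1+\rho(s)(f_0-f_1)$. At a point which is critical in $(v,s)$, either $\rho\in\{0,1\}$ or $f_0=f_1$. In the second case $df_0=df_1$, because $f_0\geq f_1$. So $F$ has there the same $1$-jet as $f_0$ or $f_1$. Hence $\del_zF>0$ at the critical points in the window, and the incidence locus is $C\times\R$, near which $F$ does not depend on $s$.

Apply the construction of Lemma~\ref{lem:normalize} with fiber variables $(v,s)$. For large $|s|$ we choose $\xi$ independent of $s$ and without $\del_s$ component. Form $\Theta_F$, and dilate $(y,v)$ but not $s$. Let $\eta_s$ be dual to $s$. On the region where $|\eta_s|<c$ or $|s|$ is large, $\Sigma_F$ degenerates to $\Lambda\times T_0^*\R^{n+N}\times\R_s$. A ball placed in $s\ll0$ is embedded by the stabilization of $e(f_1)$, and a ball placed in $s\gg0$ by that of $e(f_0)$.

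We can move the first ball to the second inside the region, preserving the Legendrian: stretch $s$ until the ball lies in $\{|\eta_s|<c\}$, translate, and undo the stretching.
\end{proof}

\section{Sheaves}\label{sec:Sh}

\subsection{Recollections}

Sheaves take values in spectra. We use the six operations and the microlocal theory of \cite{KS} in this setting; see \cite{Volpe,RS,NS,KL}. We write $\tau$ for the covector dual to the last coordinate, and $T_a$ for translation by $a$ in that coordinate. For a submersion $\pi$, we write $\pi_\sharp$ for the left adjoint of $\pi^*$. We need the following results.

\begin{itemize}
\item \emph{Quantization} \cite{GKS}. A compactly supported contact isotopy $\varphi_t$ of a cosphere bundle acts on sheaves, moving microsupports accordingly. The family $\varphi_tG$ is the unique extension of $G$ on whose microsupport the covector dual to $t$ is minus the Hamiltonian. A nonnegative isotopy gives a continuation map $G\to\varphi_1G$.
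\item \emph{Wrapping} \cite[Thm.~1.2]{Kuo}. Let $\Omega$ be open in a cosphere bundle. The inclusion of the sheaves whose microsupport avoids $\Omega$ has a left adjoint $W$. It is the filtered colimit, along continuation maps, of the actions of nonnegative isotopies compactly supported in $\Omega$.
\item \emph{The Sato sequence} \cite{Guillermou,KL}. Let $G,H$ have microsupport at infinity in one closed Legendrian in $J^1\R^n$, with $H$ compactly supported. For small $\sigma>0$ we have $\Hom(G,H)\simeq\Hom(G,T_\sigma H)$, and there is a fiber sequence
\[\Hom(G,T_{-\sigma}H)\to\Hom(G,H)\to\Hom(\mu G,\mu H).\]
\end{itemize}

\begin{lem}\label{lem:split}
The category of sheaves on $X'$ with microsupport at infinity in $\Lambda'\cup\{\tau=0\}$ is the product of $\CC_{\Lambda'}$ and the category of sheaves pulled back by $\pr:X'\to\R^n$. The same holds with $X'$ replaced by $P'_+$.
\end{lem}
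\begin{proof}
The cofiber $G'$ of $\pr^*\pr_*G\to G$ vanishes above the front. By involutivity \cite[Thm.~6.5.4]{KS}, the part of its microsupport at infinity in $\{\tau=0\}$ is invariant under vertical translation. So this part is empty, and $G'\in\CC_{\Lambda'}$. A compactly supported sheaf with microsupport in $\{\tau\geq0\}$ is killed by $\pr_*=\pr_!$. Hence the two subcategories are orthogonal in both directions.
\end{proof}

\begin{prop}\label{prop:invariance}
A stable isotopy gives a commutative square \eqref{eq:square} in which $\Phi$ is an equivalence.
\end{prop}
\begin{proof}
For $\Omega\subset J^1\R^{n+k}$ open, let $\Sh(\Omega)$ be the quotient of $\Sh(\R^{n+k}\times\R)$ by the sheaves whose microsupport avoids $\Omega$. View these quotients as left orthogonals. Along an exhaustion by balls they increase and generate $\Sh(J^1\R^{n+k})$, so the latter is their limit along the quotient functors.

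Cutting off the Hamiltonian of the stable isotopy outside the track of a ball $\Omega$, we get an equivalence $\Sh(\Omega)\simeq\Sh(\varphi_1\Omega)$. Two cut-offs differ by an isotopy supported away from $\Omega$, which acts trivially on $\Sh(\Omega)$. In the limit we get an autoequivalence of $\Sh(J^1\R^{n+k})$ which moves microsupports by $\varphi_1$.

By the proof of Lemma~\ref{lem:split}, the objects microsupported on $\Lambda\times\R^k$ form the category $\CC_\Lambda$, and likewise for $\Lambda'$. Compatibility with transport can be checked near the compact set $\Lambda\times0$. There it follows by microlocalizing the family $\varphi_tG$ for a single cut-off.
\end{proof}

\subsection{The functor defined by a generating function}

Let $B=P_+\times P'_+$. For a confined function $f$, let
\[O_f=\{z'<f\}\subset B\times\R^N,\qquad \K_f=\fib\big((O_f\to B)_\sharp\S\to\S_B\big).\]
The stalks of $\K_f$ are the reduced suspension spectra of the superlevel sets of $f$. For $F\in\CC_{\Lambda'}$ we define a sheaf on $P_+$ by
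\[\Phi_f(F)=\pr_{1*}\mathcal{H}om(\K_f,\pr_2^*F).\]
An inequality $f_0\geq f_1$ gives maps $\K_{f_1}\to\K_{f_0}$ and $\Phi_{f_0}\to\Phi_{f_1}$. If a bent form $q$ has $k$ positive squares, the superlevel sets of $f+q$ are the joins with $S^{k-1}$ of those of $f$, up to homotopy. So $\K_{f+q}\simeq\Sigma^k\K_f$, naturally in $f$. We suppress such shifts from the notation.

Suppose $f$ is admissible and generates $\Lambda$. Let $\pi:E\to X$ be the projection and put $\mathrm{ev}_f=(y,f)$. Then
\begin{equation}\label{eq:pushpull}
\Phi_f(F)\simeq\pi_*\mathrm{ev}_f^*F.
\end{equation}
Indeed, $F$ has no global sections, so $\Phi_f(F)$ is the pushforward of $F$ from $O_f$. Since $\mathrm{ev}_f$ is a submersion over the window, the boundary of $O_f$ is noncharacteristic and we may pass to the closure. Finally, the sections of $F$ on a vertical half-line $z'\leq c$ are given by its stalk at $c$.

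The pushforward \eqref{eq:pushpull} is proper on the support. By \cite[Prop.~5.4.4]{KS} its microsupport at infinity lies in $\Lambda$. So it is the sum of an object of $\CC_\Lambda$ and a constant sheaf. The same estimate with a parameter shows that $\Phi_f$ is constant along homotopies of admissible functions generating $\Lambda$.

Now let $\gamma$ be a germ. Pullback by $\mathrm{ev}_\gamma$, followed by microlocal direct image along $\pi$ \cite[Prop.~6.1.10]{KS}, defines the functor
\[\kappa_\gamma:\mu\Sh_{\Lambda'}\to\mu\Sh_\Lambda.\]
We recall the defining property of microlocal direct image. Suppose $G$ has proper support over $X$, and its microsupport meets $\{\eta=0\}$ over a neighborhood of $\Lambda$ only along $C_\gamma$, near which it lies in $\Sigma_\gamma$. Then $\mu(\pi_*G)$ along $\Lambda$ is the microlocal direct image of $\mu G$, naturally in $G$. In particular \eqref{eq:pushpull} gives
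\[\theta_f:\mu\Phi_f\simeq\kappa_\gamma\mu.\]

Direct images compose, so $\kappa_{\gamma'*\gamma}\simeq\kappa_\gamma\kappa_{\gamma'}$. With a parameter, the construction shows that $\kappa$ and $\theta$ are constant along homotopies. Up to shift, $\kappa_\delta$ is the identity, by Fourier inversion. It follows by continuity that the germs \eqref{eq:small} induce the transport. Hence so does the germ $\gamma$ of Lemma~\ref{lem:germs}.

\subsection{Wrapping}

Let $\Omega$ be the complement of $\Lambda'$ in the part of $J^1\R^n$ over $P'_+$. We let $W$ act on $\Sh(B)=\Sh(P_+)\otimes\Sh(P'_+)$ through the second factor.

\begin{lem}\label{lem:yoneda}
We have $W\K_f=\K'_f\oplus\K_f''$, where $\K'_f\in\Sh(P_+)\otimes\CC_{\Lambda'}$ and $\K''_f$ is constant in $z'$. Natural transformations $\Phi_{f_0}\to\Phi_{f_1}$ are the same as maps $\K'_{f_1}\to\K'_{f_0}$.
\end{lem}
\begin{proof}
The sheaf $\K_f$ and its wrappings have microsupport in $\{\tau\geq0\}$, so Lemma~\ref{lem:split} gives the decomposition. By adjunction we may replace $\K_f$ by $\K'_f$ in the definition of $\Phi_f$. Then $\Phi_f$ is right adjoint to $G\mapsto\pr_{2\sharp}(\pr_1^*G\otimes\K_f')$. As $\Sh(P_+)$ is self-dual, this formula identifies $\Sh(P_+)\otimes\CC_{\Lambda'}$ with the category of colimit-preserving functors $\Sh(P_+)\to\CC_{\Lambda'}$.
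\end{proof}

The next lemma is a monotone form of the construction of Chekanov and Chaperon \cite{Chekanov-gf,Chaperon}.

\begin{lem}\label{lem:wrap}
Let $f$ be admissible, and let $\varphi_t$ be a nonnegative isotopy compactly supported in $\Omega$. There is an equivalent function $f^\varphi$, obtained by repeatedly stabilizing and adding a nonnegative function which vanishes near the incidence locus, such that the resulting map $\K_f\to\K_{f^\varphi}$ is the continuation map $\K_f\to\varphi_1\K_f$.
\end{lem}
\begin{proof}
By subdividing, we may assume that $\varphi_t$ is $C^1$-small. It then has a generating function \eqref{eq:small}, where $H_t$ is compactly supported and vanishes near $\Lambda'$. We have $H_0=0$, and $\del_tH_t\geq0$ by the Hamilton--Jacobi equation. Omitting the other variables, write $f(y-a)=f(y)-a\cdot b$ with $b$ smooth. Compose $f$ with \eqref{eq:small} and substitute $\zeta+b$ for $\zeta$. The result is
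\[f_t=f+\zeta\cdot a+H_t\big(y-a,\zeta+b,f(y-a)\big).\]
The last term has compact support in the fibers, and we bend $\zeta\cdot a$ outside this support.

In the window, the critical points of $f_t$ correspond to those of $f$. The jet $(y,\del_yf,f)$ is moved by $\varphi_t$, the derivative $\del_zf$ is multiplied by a positive number, and $\del_tf_t$ is the Hamiltonian. So $f_t$ is admissible, and the family $\K_{f_t}$ satisfies the microsupport condition which characterizes $\varphi_t\K_f$.
\end{proof}

\section{The doubling trick}\label{sec:doubling}

\subsection{Cones}

\begin{lem}\label{lem:cone}
Let $f_0\geq f_1$ be confined, and put $U=\{f_0>f_1\}$. Assume that on $\overline U$ both functions have $\del_zf_i>0$ at critical points in the window, and that their incidence loci in $\overline U$ lie in $U$ and generate disjoint closed Legendrians $\Lambda_0,\Lambda_1$ over the interior of $P$. Then there is an admissible function $F$ generating $\Lambda_0\sqcup\Lambda_1$, with
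\[\Phi_F\simeq\fib(\Phi_{f_0}\to\Phi_{f_1}).\]
Up to fiberwise diffeomorphism, its germs are $f_0-s^2$ and $f_1+s^2$. Along $\Lambda_0$, the map $\Phi_F\to\Phi_{f_0}$ is compatible with the isomorphisms $\theta$.
\end{lem}
\begin{proof}
We may assume $f_0=f_1=-|v|^2$ outside a compact set. Let $m\geq0$ be a bounded function which vanishes near the incidence loci in $U$ and is positive outside $U$. Choose functions of a new variable $s$ as follows.
\begin{itemize}
\item $\rho$ is bounded and has exactly two critical points: a nondegenerate minimum $\rho(0)=0$ and a nondegenerate maximum $\rho(1)=1$.
\item $b$ is positive and bounded, with $b'>0$.
\item $r$ vanishes on $[-1,2]$ and is nonincreasing on $[-2,\infty)$. It tends to $-\infty$ at both ends, has a single maximum on $(-\infty,-2]$, and $|r|+|r'|$ is very large on that half-line.
\end{itemize}
Put
\[F_\eps=f_1+\rho(s)(f_0-f_1)+r(s)-\eps\,m\,b(s).\]
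For $\eps>0$, a critical point in the window has $s\in[0,1]$ and
\[\rho'(s)(f_0-f_1)=\eps\,m\,b'(s).\]
This forces it to lie over $U$. As $\eps\to0$, such points accumulate only where $s\in\{0,1\}$ or $f_0=f_1$. As in Proposition~\ref{prop:inequality}, the limits are critical points of $f_0$ or $f_1$ in $\overline U$, with the same $1$-jet. Near the incidence loci we have $m=0$, so $s$ is exactly $0$ or $1$. Hence $F=F_\eps$ is admissible for small $\eps$, and a reparametrization of $s$ gives the stated germs.

The open sets $O_{F_\eps}$ increase to $O_{F_0}$ as $\eps\to0$. So $\Phi_{F_0}$ is the limit of the constant system $\Phi_{F_\eps}$. For fixed $v$ in a large ball, the set $\{s:F_0>z'\}$ contains an interval around the maximum of $r$. It contains an interval around $s=1$ when $f_0>z'$, and the two merge when $f_1>z'$. Thus $\K_{F_0}=\cofib(\K_{f_1}\to\K_{f_0})$. The map to $\Phi_{f_0}$ is restriction to $s=1$, which is also how $\kappa_{f_0-s^2}$ is identified with $\kappa_{f_0}$.
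\end{proof}

\subsection{Lenses}

Write $\Lambda-a$ for the translate $T_{-a}\Lambda$. A \emph{lens of width $\eps$} along $\Lambda$ is the last member $H_1$ of a compactly supported family of sheaves $H_t$ with the following properties. We have $H_t=0$ for $t\leq0$. The microsupport at infinity of the family lies in the traces of the isotopies $\Lambda$ and $\Lambda-\eps(t)$, where $\eps(t)$ increases smoothly from $0$ to $\eps$. For example, $\cofib(T_{-\eps}G\to G)$ is a lens for every $G\in\CC_\Lambda$. The following is a form of Guillermou's doubling lemma.

\begin{lem}\label{lem:lens}
Let $\Lambda$ be a union of components of a closed Legendrian $\widetilde\Lambda$ with no Reeb chords of length $\leq2\eps$. Let $H$ be a lens of width $\eps$ along $\Lambda$.
\begin{enumerate}
\item If $G$ has microsupport at infinity in $\widetilde\Lambda$, then $\Hom(G,H)\simeq\Hom(\mu G|_\Lambda,\mu H|_\Lambda)$.
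\item If $G\in\CC_\Lambda$, an isomorphism $\mu G\simeq\mu H|_\Lambda$ lifts canonically to an isomorphism $\cofib(T_{-\eps}G\to G)\simeq H$.
\end{enumerate}
\end{lem}
\begin{proof}
For small $\sigma>0$, the microsupports at infinity of $G$ and $T_{-\sigma}H_t$ are disjoint for all $t$. By noncharacteristic deformation, $\Hom(G,T_{-\sigma}H)=\Hom(G,T_{-\sigma}H_0)=0$. The Sato sequence gives (1).

In the same way, if $G'$ is microsupported on $\Lambda-\eps$, then $\Hom(G',H)=\Hom(T_{-\sigma}G',H)=0$. So the map $G\to H$ from (1) factors uniquely through the lens $H'=\cofib(T_{-\eps}G\to G)$. The cofiber of $H'\to H$ is microsupported on $\Lambda-\eps$. It therefore has no nonzero maps to shifts of $H$ or $H'$, hence none to itself, and so it vanishes.
\end{proof}

A germ gives a lens. Extend it arbitrarily to a confined function $f$. Let $\beta\geq0$ be a cut-off function supported in the domain of the germ and equal to $1$ near its incidence locus $C$. For small $\eps$ put
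\begin{equation}\label{eq:chi}
\chi=\beta\cdot\big(f(x,z+\eps,y,v)-f(x,z,y,v)\big),\qquad S=\fib(\K_f\to\K_{f+\chi}).
\end{equation}
By excision, $S$ depends only on $f$ near the support of $\beta$. So does the functor it corepresents,
\[\Phi_\chi=\cofib(\Phi_{f+\chi}\to\Phi_f).\]
On the support of $\beta$, the functions $f$ and $f+\chi$ generate $\Lambda$ and $\Lambda-\eps$. Varying $\eps$, we see that $\Phi_\chi(F)$ is a lens.

The map $\Phi_f(F)\to\Phi_\chi(F)$ is the direct image of $\mathrm{ev}_f^*F\to\cofib(\mathrm{ev}_{f+\chi}^*F\to\mathrm{ev}_f^*F)$, which is a microlocal isomorphism along $C$. So $\mu\Phi_\chi|_\Lambda\simeq\kappa_\gamma\mu$, independently of the extension. When $f$ is admissible, naturality shows that $\Phi_f\to\Phi_\chi$ microlocalizes to $\theta_f$.

\section{The comparison problem}\label{sec:comparison}

\subsection{The main statement}

Let $f_0,f_1$ be admissible functions which agree near a set $C$ that is a union of components of both incidence loci. We say that $\nu:\Phi_{f_0}\to\Phi_{f_1}$ is \emph{the identity along $C$} if $\theta_{f_1}\circ\mu(\nu)\simeq\theta_{f_0}$ on the Legendrian generated by $C$. A \emph{lowering} of $f_1$ is an admissible function $f_1^-\leq f_1$ such that $Z=\{f_1^-=f_1\}$ is a small compact neighborhood of $C$.

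\begin{prop}\label{prop:realize}
Let $\nu$ be the identity along $C$, and let $f_1^-$ be a lowering of $f_1$. Then there are admissible functions $F_0\geq F_1$, equivalent to $f_0$ and $f_1^-$ respectively, such that:
\begin{itemize}
\item $F_0=F_1$ near $C$, and $F_0>F_1$ on the rest of both incidence loci;
\item the induced map $\Phi_{F_0}\to\Phi_{F_1}$ is the composite $\Phi_{f_0}\xrightarrow{\nu}\Phi_{f_1}\to\Phi_{f_1^-}$.
\end{itemize}
\end{prop}

We prove this in the next three subsections. We pass from $\nu$ to a map of sheaves, then to a map of spaces, and finally to an inequality.

\subsection{From functors to sheaves}

Form $\chi$ and $S$ as in \eqref{eq:chi}, with $\beta$ positive on $Z$ and supported where $f_0=f_1$. We have maps $S\to\K_{f_0}$ and $S\to\K_{f_1}$. By Lemma~\ref{lem:lens}(1), $\nu$ commutes with the maps to $\Phi_\chi$. The sheaf $S$ has compact support in $z'$, so it has no nonzero maps to sheaves which are constant in $z'$. The proof of Lemma~\ref{lem:yoneda} also applies to $S$. Therefore $\nu$ gives a map $\K_{f_1}\to W\K_{f_0}$ under $S$. Equivalently, it gives a null-homotopy of
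\begin{equation}\label{eq:null}
\Sigma^{-1}\K_{f_1+\chi}\to S\to\K_{f_0}\to W\K_{f_0}.
\end{equation}

Choose an open set $U\supset Z$ with compact closure in $\{\chi>0\}$. Let $\beta_1$ be a cut-off function equal to $1$ on $U$ and supported in $\{\chi>0\}$, and put $f_2=f_1-\frac12(1-\beta_1)(f_1-f_1^-)$. For some $\sigma>0$ we then have, on the compact region which matters,
\[f_2=f_1\text{ on }U,\qquad f_2>f_1^-\text{ outside }Z,\qquad f_2\leq f_1,\qquad f_2\leq f_1+\chi-2\sigma.\]

Shrink $B$ slightly. The new $B$ and the new $O_{f_1+\chi-\sigma}$ are relatively compact in the old $B$ and the old $O_{f_1+\chi}$. Sections over compact sets commute with filtered colimits. So the restriction of the null-homotopy of \eqref{eq:null} to $\Sigma^{-1}\K_{f_1+\chi-\sigma}$ lifts to a finite stage $\varphi_1\K_{f_0}$ of the wrapping. This gives a map
\[u:\K_{f_2}\to\varphi_1\K_{f_0}\]
which induces $\Phi_{f_0}\to\Phi_{f_1}\to\Phi_{f_2}$. On $S'=\fib(\K_{f_2}\to\K_{f_1+\chi-\sigma})$, it restricts to $S'\to S\to\varphi_1\K_{f_0}$.

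Let $O_U\subset O_U^\sigma$ be the parts of $O_{f_2}\subset O_{f_2+\sigma}$ lying over $U$. Put
\[D=\fib\big((O_U\to B)_\sharp\S\to(O^\sigma_U\to B)_\sharp\S\big).\]
Then $D$ maps to $S'$. So $u$ restricts on $D$ to the map induced by the inclusion $O_U\subset O_{f_0}$ and continuation.

Now replace $f_0$ by the function $f_0^\varphi$ of Lemma~\ref{lem:wrap}. Stabilize $f_2$ by the same bent forms, and multiply $U$ by a small ball. Stabilize $f_1^-$ by slightly smaller functions, which agree with these forms only near the origin. The suspension isomorphism is natural, so we have arrived at the following situation.

\begin{itemize}
\item[$(*)$] We have $f_0\geq f_2$ on $U$, and $f_2>f_1^-$ outside a compact set $Z\subset U$. The three functions agree near $C$. The desired natural transformation is induced by a map $u:\K_{f_2}\to\K_{f_0}$, whose restriction to $D$ is induced by $O_U\subset O_{f_0}$.
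\end{itemize}

\subsection{From sheaves to spaces}

\begin{lem}\label{lem:spaces}
After a further stabilization preserving $(*)$, the map $u$ is induced by a smooth map $G:O_{f_2}\to O_{f_0}$ over $B$ which is the inclusion over a neighborhood of $Z$.
\end{lem}
\begin{proof}
Let $d=\dim B+N$. Stabilize as above by a bent form with $k\geq d+4$ positive squares and no negative ones. We mark the stabilized objects with a hat.

The local sections of the submersion $\widehat O_{f_0}\to B$ form a sheaf of spaces, whose stalks are the fibers. These fibers are joins with $S^{k-1}$, so they are $(k-2)$-connected. They have a base point at the maximum of the bent form, and the associated sheaf of suspension spectra is $\Sigma^k\K_{f_0}$. By Freudenthal's theorem, the map from the sheaf of spaces to $\Omega^\infty\Sigma^k\K_{f_0}$ is $(2k-3)$-connected on stalks.

Let $O\subset\widehat O_{f_2}$ be open. It is a manifold of dimension $d+k\leq2k-4$. So homotopy classes of maps $O\to\widehat O_{f_0}$ over $B$ correspond bijectively to homotopy classes of maps $(O\to B)_\sharp\S\to\Sigma^k\K_{f_0}$. In particular $\Sigma^ku$ is induced by a map $G:\widehat O_{f_2}\to\widehat O_{f_0}$.

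Apply the same bijection to the part $O$ of $\widehat O_{f_2}$ lying over $U\times\{|w|^2<\sigma\}$. The fiber of $O$ in the $w$-direction is a ball over $O_U$, and a spherical shell over $O_U^\sigma\setminus O_U$. This gives a cofiber sequence
\[(O_U^\sigma\to B)_\sharp\S\to(O\to B)_\sharp\S\to\Sigma^kD.\]
The manifold $O_U^\sigma$ has dimension $d$, while $\Sigma^k\K_{f_0}$ is $(k-1)$-connective. So the first term and its suspension have no essential maps to $\Sigma^k\K_{f_0}$. Hence maps $O\to\widehat O_{f_0}$ over $B$ are classified by maps $D\to\K_{f_0}$.

The restriction of $G$ corresponds to $u|_D$, and the inclusion corresponds to the map induced by $O_U\subset O_{f_0}$. These agree by $(*)$. So $G|_O$ is homotopic to the inclusion. We choose the stabilization of $f_1^-$ so that $\widehat Z\subset U\times\{|w|^2<\sigma\}$, and cut off the homotopy outside a neighborhood of $\widehat Z$. Smooth approximation finishes the proof.
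\end{proof}

\subsection{From spaces to inequalities}

We drop the hats and omit the variables $(x,z,y)$. Fix $c>1$ such that $[-c,c]$ lies in the $z'$-range of $B$. Where $G$ is not the inclusion and $f_1^-\geq-c$, we have $f_1^-<f_2$. There we evaluate $G$ at a smoothly chosen level $z'(v)$ with
\[\min(f_1^-(v),c)<z'(v)<f_2(v).\]
Extending arbitrarily, we obtain a smooth fiberwise map $g:\R^N\to\R^N$. It is the identity on a compact neighborhood $Z_1\subset U$ of $Z$, and
\begin{equation}\label{eq:strict}
f_0(g(v))>\min(f_1^-(v),c)\qquad\text{on }\{f_1^-\geq-c\}\setminus\mathrm{int}\,Z_1.
\end{equation}

On $\R^N\times\R^N\ni(v_0,v_1)$, put $a=v_0-g(v_1)$ and
\[F_0=f_0(v_0)-\eps|v_0-v_1|^2,\qquad F_1=f_1^-(v_1+a)-R(a).\]
Here $R\geq\eps|a|^2$ is a radial function without critical points away from the origin. It equals $\eps|a|^2$ near the origin and is very large for $|a|\geq r$. Both $(v_0,v_0-v_1)$ and $(v_1+a,a)$ are global fiber coordinates. So $F_0$ and $F_1$ are equivalent to $f_0$ and $f_1^-$.

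Fix $1<c'<c$, and take $\eps$ and $r$ small. There are three cases.
\begin{itemize}
\item If $|a|\geq r$ or $f_1^-(v_1)<-c$, then $F_1<-c'$.
\item If $|a|<r$ and $v_1\in Z_1$, then $v_1+a=v_0\in U$. So
\[F_0-F_1=(f_0-f_1^-)(v_0)+R(a)-\eps|a|^2\geq0.\]
Equality holds near $C$, and it requires $v_0\in Z$.
\item Otherwise $F_0>\min(F_1,c')$, by \eqref{eq:strict} and compactness.
\end{itemize}

Compose both functions with a nondecreasing function which is the identity near the window and locally constant outside $[-c',c']$. Then $F_0\geq F_1$ everywhere, with strict inequality on the other components of the incidence loci. The set $O_{F_1}$ retracts onto $\{a=0\}$, and $O_{F_0}$ is homotopy equivalent to $O_{f_0}$ by the coordinate $v_0$. Under these identifications the inclusion $O_{F_1}\subset O_{F_0}$ is $g$, which is homotopic to $G$ by sliding the level. This proves Proposition~\ref{prop:realize}.\qed

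\section{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:gf}]
(2) Apply Proposition~\ref{prop:realize} with $C$ the whole incidence locus and $f_1^-$ close enough to $f_1$ to be equivalent to it. Proposition~\ref{prop:inequality} then gives $e(f_0)\sim e(F_0)\sim e(F_1)\sim e(f_1)$. Note that we only used a natural transformation which is the identity along $C$. In particular, constant summands of $\Phi_{f_0}$ and $\Phi_{f_1}$ play no role.

(1) For $a<b$ put $\Phi^{[a,b]}=\cofib(T_{-b}\Phi\to T_{-a}\Phi)$. We work over $P=[-1,1]^n\times[-4,1]$. We will construct, for an increasing sequence of numbers $a$, an admissible function $f_0$ with these properties:
\begin{itemize}
\item it generates $\Lambda\sqcup(\Lambda-a)$, and its germs are $\gamma$ and the translate of $\gamma$, up to stabilization and fiberwise diffeomorphism;
\item $\Phi_{f_0}\simeq\Phi^{[0,a]}$, compatibly with $\theta_{f_0}$ and $\theta$ along $\Lambda$.
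\end{itemize}

To start, extend $\gamma$ to a confined function $f$, and take $\chi$ as in \eqref{eq:chi}. Apply Lemma~\ref{lem:cone} to $f+\chi\geq f$. We get an admissible function $\ell$ for $\Lambda\sqcup(\Lambda-\eps)$, and the values of $\Phi_\ell$ are lenses. By Lemma~\ref{lem:lens}(2), $\theta_\ell^{-1}\theta$ lifts to an isomorphism $\Phi^{[0,\eps]}\simeq\Phi_\ell$. This is the case $a=\eps$.

Given $f_0$ for some $a$, let $f_1$ be the translate of $\ell$ which generates $(\Lambda-a)\sqcup(\Lambda-a-\eps)$. After stabilizations and fiberwise diffeomorphisms, $f_0$ and $f_1$ agree near the part $C$ of their incidence loci which generates $\Lambda-a$. Consider the fiber sequence
\[\Phi^{[0,a+\eps]}\to\Phi^{[0,a]}\xrightarrow{\ \nu\ }\Sigma\Phi^{[a,a+\eps]}.\]
The map $\nu$ is a microlocal isomorphism along $\Lambda-a$. By Lemma~\ref{lem:lens}(2), we can identify its target with $\Phi_{f_1}$ in such a way that $\nu$ is the identity along $C$.

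Choose a lowering $f_1^-$ close to $f_1$ which equals $f_1(x,z-\sigma,y,v)$ near the rest of the incidence locus. Here $0<\sigma<\eps/2$ is small, and $a'=a+\eps-\sigma$ is not the length of a Reeb chord of $\Lambda$; this is possible by Sard's theorem. The lowering moves $\Lambda-a-\eps$ to $\Lambda-a'$ by a nonnegative Legendrian isotopy. By uniqueness of quantization, $\Phi_{f_1}\to\Phi_{f_1^-}$ is the natural map $\Sigma\Phi^{[a,a+\eps]}\to\Sigma\Phi^{[a,a']}$.

Apply Proposition~\ref{prop:realize}, and then Lemma~\ref{lem:cone} to $F_0\geq F_1$. The locus $C$ disappears, since $F_0=F_1$ near it. The result generates $\Lambda\sqcup(\Lambda-a')$ with the required germs. Its functor is
\[\fib\big(\Phi^{[0,a]}\to\Sigma\Phi^{[a,a']}\big)=\Phi^{[0,a']},\]
and the compatibility with $\theta$ is preserved.

Each step increases $a$ by at least $\eps/2$. We stop once $a\geq2$ and restrict to the box $[-1,1]^{n+1}$. There $\Lambda-a$ is absent and $\Phi^{[0,a]}=\Phi$.

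For a path of germs $\gamma_t$, we transport $\theta$ along the path and repeat the construction with $P\times[0,1]$ in place of $P$. All the sheaves $\Phi_f(F)$ and all lenses are constant in $t$, so Lemma~\ref{lem:lens} still applies. The other steps treat $t$ as one more base variable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
One direction is Proposition~\ref{prop:invariance}. For the other, let $\gamma,\gamma'$ be the germs of Lemma~\ref{lem:germs}. Since $\kappa_\gamma$ is the transport, \eqref{eq:square} gives an isomorphism $\theta:\mu\Phi\simeq\kappa_\gamma\mu$. Let $f$ realize $(\gamma,\Phi,\theta)$ as in Theorem~\ref{thm:gf}(1). We show that a stabilization of $e(f)$ is invertible.

Subtract from the diagonal $\delta$ a superlinear function of $\zeta$ which vanishes on a large ball. The result $\hat\delta$ is admissible and homotopic to $\delta$. Let $\Psi:\CC_\Lambda\to\CC_\Lambda$ be $\Phi_{\hat\delta}$ with any constant summand removed. Let $\gamma_t$ be a stable homotopy from $\gamma'*\gamma$ to the germ of $\delta$. Transporting $\theta_{\hat\delta}$ gives isomorphisms $\theta_t:\mu\Psi\simeq\kappa_{\gamma_t}\mu$. As $\Phi$ and $\kappa_\gamma$ are equivalences, there is an isomorphism
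\[\theta':\mu\Phi^{-1}\Psi\simeq\kappa_{\gamma'}\mu\]
whose composite with $\theta$ is $\theta_0$. Let $f'$ realize $(\gamma',\Phi^{-1}\Psi,\theta')$. We regard $f$ and $f'$ as generating functions by Lemma~\ref{lem:normalize}.

The composite $f'*f$ is not confined, so we modify it. Put
\[F_R=f'*f-\psi(|y|-R)-\psi(|v|-R),\]
where $R$ is large and $\psi$ is nondecreasing, unbounded, and zero on negative numbers. We require $\psi'$ to be very large wherever $\psi$ is not very small. This creates no incidence points, even approximately. Indeed, where the correction is nonzero, $(y,f)$ lies outside $P'$. If the correction is small there, we use the tameness of $f'$. If not, its derivative dominates the bounded derivative of $f'*f$. Positivity is unaffected, as $\xi$ has compact support in $v$. So $F_R$ is admissible, and letting $R\to\infty$ is a homotopy to $f'*f$.

Compute $\Phi_{F_R}(G)$ by \eqref{eq:pushpull}, pushing forward first along $(u,v')$. On the region $|y|,|v|<R$ this first step gives $\mathrm{ev}_f^*\Phi_{f'}(G)$, by proper base change. That sheaf has proper support over $X$. The system $\Phi_{F_R}$ is constant in $R$, and direct image commutes with limits. Hence $\Phi_{F_R}\simeq\Phi_f\Phi_{f'}\simeq\Psi$. By the transitivity and naturality of microlocal direct image, $\theta_{F_R}$ is the composite of $\theta$ and $\theta'$. So $F_R$ realizes $(\gamma_0,\Psi,\theta_0)$.

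By Theorem~\ref{thm:gf}(1), there is a homotopy $g_t$ of admissible functions realizing $(\gamma_t,\Psi,\theta_t)$. By Theorem~\ref{thm:gf}(2),
\[e(f'*f)=e(F_R)\sim e(g_0)=e(g_1)\sim e(\hat\delta)=e(\delta).\]
Proposition~\ref{prop:e} now shows that a stabilization of $e(f)$ has a left inverse. The same argument for $\gamma*\gamma'$, with a new choice of $f'$, gives a right inverse. So $\Lambda\times\R^k$ and $\Lambda'\times\R^k$ are isomorphic for some $k$, and Proposition~\ref{prop:mazur} concludes the proof.
\end{proof}

\section{Examples and applications}\label{sec:examples}

\subsection{Recognizing the unknot}

Let $\mathbf s(f)$ be the sheaf of spectra associated in \cite{CS} to an ordinary tame generating function $f$. For the Legendrian unknot $U$ with its standard generating function $f_U$, a sheaf is determined by its stalk inside the front. So $E\mapsto E\otimes\mathbf s(f_U)$ is an equivalence from spectra to $\CC_U$.

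\begin{cor}
A closed Legendrian $\Lambda\subset J^1\R^n$ is stably isotopic to the unknot if and only if it is a homotopy sphere and has a tame generating function $f$ for which $E\mapsto E\otimes\mathbf s(f)$ is an equivalence from spectra to $\CC_\Lambda$.
\end{cor}
\begin{proof}
A generating function gives a null-homotopy of the stable Gauss map. This amounts to a stable framing of the tangent bundle, together with a homotopy from its complexification to the canonical trivialization. The framings of $\Lambda$ and $U$ make any homotopy equivalence $\Lambda\to U$ tangential. By \cite{Mazur}, it is realized with its tangential data by a diffeomorphism $\Lambda\times\R^k\to U\times\R^k$.

By the $h$-principle \cite{EM}, there is then a stable regular homotopy whose homotopy of Gauss maps is the concatenation of the two null-homotopies. The microsheaf $\mu\mathbf s(f)$ is the image of the null-homotopy under the $J$-homomorphism \cite{Jin,CS}. So transport takes $\mu\mathbf s(f_U)$ to $\mu\mathbf s(f)$. A colimit-preserving functor out of spectra is determined by its value on $\S$. We therefore get the square \eqref{eq:square}, and Theorem~\ref{thm:main} applies.

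Conversely, a stable isotopy transports both $\mathbf s(f_U)$ and the null-homotopy to $\Lambda$, compatibly. By the main theorem of \cite{CS}, these come from a tame generating function.
\end{proof}

\subsection{Splitting links}

Let $\Lambda=\Lambda_1\sqcup\Lambda_2$. The associated \emph{split} link is obtained by translating $\Lambda_2$ far away in the $x$-direction.

\begin{cor}
There is a stable isotopy from $\Lambda$ to the split link, respecting the two parts, if and only if the direct sum functor $\CC_{\Lambda_1}\times\CC_{\Lambda_2}\to\CC_\Lambda$ is an equivalence.
\end{cor}
\begin{proof}
The functor is an equivalence for the split link. The subcategory $\CC_{\Lambda_1}$ is defined by the vanishing of $\mu$ on $\Lambda_2$, and vice versa. So the condition is preserved by the equivalence of Proposition~\ref{prop:invariance}. Conversely, the translation is a regular homotopy. Translating the second summand gives an equivalence compatible with its transport.
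\end{proof}

\subsection{The role of stabilization}

\begin{example}\label{ex:zigzag}
Suppose the front of a Legendrian knot $\Lambda\subset J^1\R$ has a zigzag. Then every microstalk vanishes and $\CC_\Lambda=0$; see \cite{STZ}. Two such knots with the same rotation number are regularly homotopic, so they are stably isotopic by Theorem~\ref{thm:main}. Their knot types and Thurston--Bennequin numbers may differ. So one cannot take $k=0$.
\end{example}

The number $k$ in our proof grows with the amount of wrapping, and hence with the complexity of $\Phi$.

\begin{question}
Can $k$ be bounded in terms of $n$ alone?
\end{question}

\begin{thebibliography}{99}
\small
\bibitem{AGI} D.~\'Alvarez-Gavela and K.~Igusa, \emph{A Legendrian Turaev torsion via generating families}, arXiv:1911.01393.
\bibitem{AE} J.~Asplund and T.~Ekholm, \emph{Chekanov--Eliashberg dg-algebras for singular Legendrians}, J. Symplectic Geom. 20 (2022).
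\bibitem{Chaperon} M.~Chaperon, \emph{On generating families}, in The Floer Memorial Volume, Birkh\"auser, 1995.
\bibitem{Chekanov-gf} Yu.~Chekanov, \emph{Critical points of quasi-functions and generating families of Legendrian manifolds}, Funct. Anal. Appl. 30 (1996).
\bibitem{Chekanov-dga} Yu.~Chekanov, \emph{Differential algebra of Legendrian links}, Invent. Math. 150 (2002).
\bibitem{Courte} S.~Courte, \emph{Legendrian submanifolds with Hamiltonian isotopic symplectizations}, arXiv:1512.00606.
\bibitem{CS} S.~Courte and V.~Shende, \emph{A topological classification of generating functions}, arXiv:2606.00687.
\bibitem{DG} G.~Dimitroglou Rizell and R.~Golovko, \emph{Instability of Legendrian knottedness, and non-regular Lagrangian concordances of knots}, arXiv:2409.00290.
\bibitem{EL} T.~Ekholm and Y.~Lekili, \emph{Duality between Lagrangian and Legendrian invariants}, Geom. Topol. 27 (2023).
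\bibitem{EM} Y.~Eliashberg and N.~Mishachev, \emph{Introduction to the $h$-principle}, Amer. Math. Soc., 2002.
\bibitem{GPS} S.~Ganatra, J.~Pardon and V.~Shende, \emph{Microlocal Morse theory of wrapped Fukaya categories}, Ann. of Math. 199 (2024).
\bibitem{Guillermou} S.~Guillermou, \emph{Sheaves and symplectic geometry of cotangent bundles}, arXiv:1905.07341.
\bibitem{GKS} S.~Guillermou, M.~Kashiwara and P.~Schapira, \emph{Sheaf quantization of Hamiltonian isotopies and applications to nondisplaceability problems}, Duke Math. J. 161 (2012).
\bibitem{Jin} X.~Jin, \emph{Microlocal sheaf categories and the $J$-homomorphism}, arXiv:2004.14270.
\bibitem{KS} M.~Kashiwara and P.~Schapira, \emph{Sheaves on manifolds}, Springer, 1990.
\bibitem{Kuo} C.~Kuo, \emph{Wrapped sheaves}, arXiv:2102.06791.
\bibitem{KL} C.~Kuo and W.~Li, \emph{Spherical adjunction and Serre functor from microlocalization}, arXiv:2210.06643.
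\bibitem{LST} O.~Lazarev, Z.~Sylvan and H.~L.~Tanaka, \emph{The infinity-category of stabilized Liouville sectors}, arXiv:2110.11754.
\bibitem{Mazur} B.~Mazur, \emph{Stable equivalence of differentiable manifolds}, Bull. Amer. Math. Soc. 67 (1961).
\bibitem{Murphy} E.~Murphy, \emph{Loose Legendrian embeddings in high dimensional contact manifolds}, arXiv:1201.2245.
\bibitem{NS} D.~Nadler and V.~Shende, \emph{Sheaf quantization in Weinstein symplectic manifolds}, arXiv:2007.10154.
\bibitem{RS} M.~Robalo and P.~Schapira, \emph{A lemma for microlocal sheaf theory in the $\infty$-categorical setting}, arXiv:1611.06789.
\bibitem{STZ} V.~Shende, D.~Treumann and E.~Zaslow, \emph{Legendrian knots and constructible sheaves}, Invent. Math. 207 (2017).
\bibitem{Traynor} L.~Traynor, \emph{Generating function polynomials for Legendrian links}, Geom. Topol. 5 (2001).
\bibitem{Volpe} M.~Volpe, \emph{The six operations in topology}, arXiv:2110.10212.
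\end{thebibliography}

\end{document}
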